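\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs,microtype}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\St}{\mathcal S}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\title{Divergence of the Birkhoff normal form\\ at the stable Lagrange triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that, for all masses outside a countable union of analytic arcs, the
Birkhoff normal form of the planar three-body problem diverges at the linearly
stable circular Lagrange solution and at every nonresonant linearly stable
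elliptic one. For the same masses, the reduced problem has no real-analytic first
integral independent of the energy in any neighborhood of these solutions. Both
results follow from the nonvanishing of the leading coefficient at every resonance
of order at least five, for each of the two Floquet modes. We continue this
coefficient along its resonance curve to the collision limit, where it becomes an
algebraic number with a positive Galois conjugate.
\end{abstract}

\section{Introduction and main results}

We study the nonlinear dynamics near the linearly stable equilateral solutions of
the planar three-body problem with three positive masses. Near a nonresonant
solution of this kind the motion is integrable to every finite order, and the
Birkhoff normal form records the resulting formal dynamics. We show that for almost
all masses this series diverges, and that the energy is the only local analytic
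integral.

Normalize $m_0+m_1+m_2=1$ and put
\[
 \sigma=m_0m_1+m_1m_2+m_2m_0,\qquad \beta=27\sigma .
\]
Fixing the center of mass and a nonzero angular momentum, and dividing by rotations,
gives an analytic Hamiltonian $H$ on a six-dimensional symplectic manifold
$\mathcal P$. The Lagrange solutions of one orientation fill an invariant symplectic
disc $\mathcal D\subset\mathcal P$. Its center $\Gamma_0$ is the circular solution,
and the elliptic solutions $\Gamma_e$, $0<e<1$, are closed orbits around it with
action $J=J(e)$. In true anomaly $v$, the linearization transverse to $\mathcal D$
is the essential equation \cite{MS}
\begin{equation}\label{eq:ess}
 w''+2iw'=q^{-1}D_\kappa w,\qquad q=1+e\cos v,\quad
 D_\kappa=\operatorname{diag}(3-\kappa,\kappa),\quad \beta=4\kappa(3-\kappa),
\end{equation}
where $w=w_1+iw_2\in\C=\R^2$. Let $\St$ be the set of $(\beta,e)$, $0\le e<1$, at
which its multipliers are four distinct unit numbers $\exp(\pm2\pi i\omega_1)$,
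$\exp(\pm2\pi i\omega_2)$. We call $\Gamma_e$ \emph{nonresonant} if
$1,\omega_1,\omega_2$ are rationally independent. In that case a formal symplectic
change of variables turns $H$ into a formal power series in $J-J(e)$ and two
transverse actions $I_1,I_2$. This is the \emph{Birkhoff normal form} at $\Gamma_e$.
For $e=0$ it is the classical normal form at an elliptic equilibrium with three
degrees of freedom \cite{SM}.

The linear problem is now understood. At $e=0$ the set $\St$ is the Gascheau--Routh
interval $0<\beta<1$ with $\beta=3/4$ removed. Hu, Long, and Sun \cite{HLS} described
the elliptic case by index theory, and Hu and Wu \cite{HW} completed the stability
diagram and found the two rates at which its antiperiodic curves approach collision.
Low-order terms of the normal form at $\Gamma_0$ were used by Yu \cite{Yu} to study
KAM stability.

Convergence is a question about all orders. Poincar\'e \cite{Poi} showed how dense
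resonances destroy first integrals, and Siegel \cite{Sie} proved that the normalizing
transformation diverges for generic Hamiltonians. Eliasson asked whether the normal
form itself can diverge. P\'erez-Marco \cite{PM} reduced the generic case to the
existence of examples, Gong \cite{Gong} and Fayad \cite{Fay} constructed examples,
and Krikorian \cite{Kri} proved generic divergence. These results concern generic or
specially built systems. For the three-body problem, Tsygvintsev \cite{Tsy} and
Boucher and Weil \cite{BW} proved meromorphic nonintegrability along the complexified
parabolic Lagrange solution, and Moeckel \cite{Moe} found chaotic motion near triple
collision. Neither kind of result excludes an integral defined only near a real stable
solution. To our knowledge, the literature decides neither convergence nor local
integrability at a stable Lagrange solution of the problem with three positive masses.

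There is a set $\E$ of mass triples, contained in a countable union of real-analytic
arcs, for which the following three theorems hold. In particular, $\E$ has measure
zero and is meager.

\begin{theorem}[Divergence of the normal form]\label{th:div}
Let the masses lie outside $\E$. If $\beta<1$, then $\Gamma_0$ is nonresonant and the
Birkhoff normal form at $\Gamma_0$ diverges. Among the $e$ with $(\beta,e)\in\St$, all
but countably many give nonresonant orbits $\Gamma_e$, and the Birkhoff normal form
diverges at every one of these orbits.
\end{theorem}

\begin{theorem}[Absence of local integrals]\label{th:int}
Let the masses lie outside $\E$, and let $(\beta,e)\in\St$. Every real-analytic first
integral $F$ on a connected neighborhood of $\Gamma_e$ in $\mathcal P$ satisfies
$dF\wedge dH=0$.
\end{theorem}

\begin{theorem}[Nonvanishing at every resonance]\label{th:res}
Let the masses lie outside $\E$, let $(\beta,e)\in\St$ with $e>0$, and suppose that
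$\omega_j=p/n$ in lowest terms with $n\ge5$. Then the other frequency is irrational,
and the coefficient of the resonant monomial of degree $n$ in the normal form
\eqref{eq:resnf} is nonzero. For each $j\in\{1,2\}$, such eccentricities are dense in
$\{e:(\beta,e)\in\St\}$.
\end{theorem}

No Liouville condition on the frequencies is involved, and both components of the
stable region are covered. We do not show that $\E$ is empty. The restricted problem
lies on the boundary of the mass triangle and is not treated, and we make no claim
about Lyapunov instability.

The argument has four steps. First, the resonant coefficient is meromorphic on a
connected surface of parameters which reaches $e=1$ and contains systems with one
negative mass, so one nonzero value there is enough. Second, for suitable masses of
this kind the return map degenerates, as $e\to1$, to an explicit second-order
recursion. There is one recursion for each of the two scales of \cite{HW}, and the
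first is a relative of the Kepler map of cometary dynamics \cite{Pet}. Third, both
recursions have positive rational Taylor coefficients. A Galois automorphism moves the
multiplier to $\exp(2\pi i/n)$, where all divisors have one sign, as they do for the
semistandard map of Greene and Percival \cite{GP}. Fourth, each resonance produces a
pole of a Birkhoff coefficient as a function of $J$. The small-divisor term responsible
is the one in Gong's examples, and the use of an action variable to sweep through
resonances is Fayad's mechanism. Here that action is supplied by the Kepler family.

Section~\ref{sec:curves} locates the resonance curves, and Section~\ref{sec:obs}
introduces the obstruction and proves two algebraic lemmas. Section~\ref{sec:coll}
carries out the collision limits. Section~\ref{sec:nf} proves the three theorems, and
Appendix~\ref{app:mel} computes the Melnikov function of two parabolas.

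\section{The side equations and the resonance curves}\label{sec:curves}

Put $\varrho=\exp(2\pi i/3)$, $f(y)=y/|y|^3$, and
$\langle y,y'\rangle=\operatorname{Re}(y\overline{y'})$. Write the side from body $l+2$
to body $l+1$ as $\varrho^ly_l$, with indices modulo three. Newton's equations become
\begin{equation}\label{eq:sides}
 \ddot y_l+f(y_l)=m_l\varrho^{-l}\Lambda,\qquad
 \Lambda=\sum_l\varrho^lf(y_l),\qquad y_0=-\varrho y_1-\varrho^2y_2 .
\end{equation}
We use these equations for real masses of arbitrary sign with sum one. They always
conserve
\begin{equation}\label{eq:H}
 H=\sum_lm_{l+1}m_{l+2}E_l,\qquad E_l=\tfrac12|\dot y_l|^2-1/|y_l| .
\end{equation}
The Lagrange solutions are the Kepler orbits $y_0=y_1=y_2$. (The other orientation is
obtained by reflection and time reversal.) In holomorphic extensions, real and imaginary
parts are complexified separately. For $y_2=y_1(1+w)$ we have
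\begin{equation}\label{eq:Lam}
 \Lambda=\tfrac{3\sqrt3}{2}\,i\bar w\,f(y_1)+O(|w|^2/|y_1|^2).
\end{equation}
Thus $w$ satisfies the linearized equation $w''+2iw'=\frac32(w+b\bar w)/q$, where
\[
 b=1-\tfrac32(m_1+m_2)+\tfrac{\sqrt3}2i(m_1-m_2),\qquad |b|^2=1-\beta/9 .
\]
After a constant rotation this is \eqref{eq:ess}, whatever the signs of the masses.

For $0<e<1$, let $\Phi$ be the return map of \eqref{eq:sides}, modulo rotations, to the
section on which $y_1$ is at pericenter. We consider it near the fixed point given by the
Lagrange orbit of period $2\pi$. It depends analytically on $e$ and the masses. The
variations with $w=0$ are Keplerian and have only the multiplier $1$. Hence for
$\lambda\ne1$ the spaces $\ker(D\Phi-\lambda)$ and $\ker(M-\lambda)$ are isomorphic,
where $M$ is the monodromy of \eqref{eq:ess}.

Put $\eta=\sqrt{1-e^2}$, and call $\lambda+\lambda^{-1}$ the reduced trace of a
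multiplier $\lambda$. We use the following known facts for $0<e<1$ and $0<\beta<9$.
\begin{itemize}
\item[(a)] \cite[Theorems~1.1 and~1.5, Section~6]{HLS} The number $1$ is not a multiplier.
A unit number $\zeta\ne1$ is a multiplier exactly at two values
$\beta_1(e,\zeta)\le\beta_2(e,\zeta)$, counted with nullity, which are analytic in $e$ and
tend to $0$ as $e\to1$. The Morse index of \eqref{eq:ess} on functions with
$w(v+2\pi)=\zeta w(v)$ is zero for $\beta\ge\beta_2(e,\zeta)$.
\item[(b)] \cite[Theorem~1.3]{HW} Every eigenspace of $M$ is one-dimensional. Write
$\beta_s<\beta_m$ for the two values at $\zeta=-1$. There are two distinct elliptic pairs
for $\beta<\beta_s$, and one elliptic and one negative real pair for
$\beta_s<\beta<\beta_m$. For $e$ near $1$ there is no nonreal unit multiplier when
$\beta\ge\beta_m$.
\item[(c)] \cite[Theorem~1.2]{HW} As $e\to1$, $\beta_s\asymp\eta^5$ and
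$\beta_m\asymp\eta^{1/2}$.
\end{itemize}

\begin{lemma}[The two resonance curves]\label{lem:curves}
Fix a unit number $\zeta\ne\pm1$.
\begin{itemize}
\item[(i)] As $e\to1$, $\beta_1(e,\zeta)\lesssim\eta^5$ and
$\beta_2(e,\zeta)\asymp\eta^{1/2}$.
\item[(ii)] Along each of the two curves, the other reduced trace
$\operatorname{tr}M-\zeta-\zeta^{-1}$ takes any given value in $[-2,2]$ only on a discrete
set of $e\in(0,1)$.
\item[(iii)] For fixed $\beta>0$, $\zeta$ is not a multiplier throughout an interval of
eccentricities.
\end{itemize}
\end{lemma}

\begin{proof}
The smaller reduced trace passes from $2$ to $-2$ as $\beta$ goes from $0$ to $\beta_s$, so
$\beta_1<\beta_s$. By (b), $\beta_2<\beta_m$ for $e$ near $1$. For the lower bound on
$\beta_2$, consider the quadratic form of \eqref{eq:ess},
\[
 Q=\int_{-\pi}^{\pi}\Bigl(|w_2'+2w_1|^2+|w_1'|^2
   +\bigl((3-\kappa)/q-4\bigr)|w_1|^2+\kappa|w_2|^2/q\Bigr)dv .
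\]
With $q_*=1+\cos v$ and $\delta=\eta^{1/2}$, evaluate it on the $\zeta$-twisted function
\[
 w_1=q_*\cos v,\qquad
 w_2=-\sin v\,(2+\cos v)-\delta(v+\pi)+2\pi\delta/(1-\zeta).
\]
Here $w_2'+2w_1=1-\delta$, $\int(w_1'^2+(3/q_*-4)w_1^2)=-2\pi$, and
$|w_2|^2\lesssim q_*+\delta^2$. Since $q\ge eq_*$ and $\int q^{-1}=2\pi/\eta$, we get
$Q\le-4\pi\eta^{1/2}+O(\eta)+O(\kappa)$. This is negative when $\kappa/\eta^{1/2}$ is
small, which proves (i).

The function in (ii) is analytic, so it suffices to show that it is not identically equal
to a number in $[-2,2]$. On the upper curve it is below $-2$ for $e$ near $1$, because
$\beta_s<\beta_2<\beta_m$ there. Now fix a unit number $\xi\ne\pm1$. By (i), for $e$ near
$1$ the value $\xi+\xi^{-1}$ is a reduced trace at only one $\beta<\beta_s$, and there it
is the smaller trace. The larger trace therefore omits this value on $(0,\beta_s)$, and it
also omits $\pm2$. Taking $\xi=\zeta$ shows that the function in (ii) is the larger trace
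on the lower curve, and arbitrary $\xi$ then gives (ii). Finally, if (iii) failed, one of
the analytic functions $\beta_j(\cdot,\zeta)$ would be a positive constant, contrary to (a).
\end{proof}

\section{The resonant obstruction}\label{sec:obs}

In this section and the next, $\zeta$ is a primitive $n$th root of unity with $n\ge5$. The
masses with sum one and a given $\beta<9$ form a circle, since
$\sum_l(m_l-1/3)^2=2/3-2\sigma$. Hence
\[
 \Sigma_j(\zeta)=\{(m_0,m_1,m_2,e):\ 0<e<1,\ \beta=\beta_j(e,\zeta)\},\qquad j=1,2,
\]
is a connected analytic cylinder. We call a point of it \emph{removable} if there is a
complex polynomial curve $\gamma(x)=\gamma_0+\gamma_1x+\dots+\gamma_{n-1}x^{n-1}$ through
the fixed point $\gamma_0$ such that
\begin{equation}\label{eq:rem}
 \Phi(\gamma(x))\equiv\gamma(\zeta x)\pmod{x^n},\qquad \gamma_1\ne0 .
\end{equation}
This property is invariant under analytic conjugation of $\Phi$.

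\begin{proposition}[Generic obstruction]\label{prop:gen}
The removable points of $\Sigma_j(\zeta)$ lie in a countable union of analytic arcs.
\end{proposition}

\begin{proof}
At order $k$, \eqref{eq:rem} equates $(D\Phi-\zeta^k)\gamma_k$ to a polynomial in
$\gamma_1,\dots,\gamma_{k-1}$. For $2\le k\le n-2$ we have $\zeta^k\ne1,\zeta^{\pm1}$. By
Lemma~\ref{lem:curves}(ii), the product $\Pi$ of the corresponding determinants
$\det(D\Phi-\zeta^k)$ vanishes only over a discrete set of $e$. Where $\Pi\ne0$, the
vector $\gamma_1$ determines $\gamma_2,\dots,\gamma_{n-2}$, and removability means that the
right side at order $n-1$ vanishes in the cokernel of $D\Phi-\zeta^{-1}$.

By (b), the kernel of $D\Phi-\zeta$ and this cokernel are analytic line bundles over all
of $\Sigma_j(\zeta)$. After multiplication by a power of $\Pi$, the obstruction is
therefore an analytic section of a line bundle over a connected surface. It is not
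identically zero by Proposition~\ref{prop:coll} below, so its zero set is a countable
union of analytic arcs and points.
\end{proof}

The next lemma supplies the nonvanishing, and the one after it transfers this from a
limit to nearby parameters. Put $\lambda_k=2-\zeta^k-\zeta^{-k}$ and
$\mathfrak m=x\C[x]/(x^n)$.

\begin{lemma}[A positive conjugate]\label{lem:pos}
Let $F(\xi)=\xi+\sum_{k\ge2}f_k\xi^k$, with all $f_k$ positive and rational. Then
\begin{equation}\label{eq:rec}
 \xi(\zeta x)-2\xi(x)+\xi(\zeta^{-1}x)=-\lambda_1F(\xi(x))
\end{equation}
has no solution $\xi\in\mathfrak m$ with $\xi'(0)\ne0$. The same holds for every series
$\xi+O(\xi^2)$ whose coefficients of degree less than $n$ are close enough to those of $F$.
\end{lemma}

\begin{proof}
Rescale $x$ so that $\xi=x+\sum_{k\ge2}a_kx^k$. Equation \eqref{eq:rec} reads
\[
 (\lambda_k-\lambda_1)a_k=\lambda_1N_k,\qquad
 N_k=[x^k]\sum_{l\ge2}f_l\,\xi^l,\qquad 2\le k\le n-1,
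\]
where $N_k$ involves only the coefficients of $\xi$ of degree less than $k$. This
determines $a_2,\dots,a_{n-2}$ and $N_{n-1}$ in $\mathbb Q(\zeta)$. Since
$\lambda_{n-1}=\lambda_1$, a solution requires $N_{n-1}=0$. Apply the automorphism of
$\mathbb Q(\zeta)$ that sends $\zeta$ to $\exp(2\pi i/n)$. It sends $\lambda_k$ to
$4\sin^2(\pi k/n)$, so the images of $\lambda_1$ and of $\lambda_k-\lambda_1$,
$2\le k\le n-2$, are positive. By induction the images of all the $a_k$ and $N_k$ are
positive, and therefore $N_{n-1}\ne0$. The last assertion follows because $N_{n-1}$ is a
polynomial in $f_2,\dots,f_{n-1}$.
\end{proof}

\begin{lemma}[Limits of formal solutions]\label{lem:lim}
Let $\Psi_\eta$ be holomorphic vector functions on a fixed neighborhood of
$0\in\C^N\times\C^N$, real on real arguments and zero at the origin, which converge
uniformly to $\Psi_0$ along a sequence $\eta\to0$. Suppose that each equation
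\begin{equation}\label{eq:Psi}
 \Psi_\eta(X(x),X(\zeta x))=0,\qquad X=\textstyle\sum_kX_kx^k\in\mathfrak m^N,
\end{equation}
has a solution with $X_1\ne0$. Put $L(\lambda)=\partial_1\Psi_0(0)+\lambda\,\partial_2\Psi_0(0)$.
Then $\ker L(\zeta)\ne0$. If this kernel is a line and $L(\zeta^k)$ is injective for
$2\le k\le n-2$, then \eqref{eq:Psi} with $\eta=0$ has a solution with $X_1\ne0$.
\end{lemma}

\begin{proof}
Rescale $x$ so that $|X_1|=1$. A subsequential limit of $X_1$ lies in $\ker L(\zeta)$. The
Taylor coefficients of $\Psi_\eta$ converge, so injectivity bounds $X_2,\dots,X_{n-2}$ in
turn. By reality and $\zeta^{n-1}=\bar\zeta$, we may add any multiple of $\overline{X_1}$
to $X_{n-1}$. Choose it so that $X_{n-1}\perp\overline{X_1}$. The limit of $\overline{X_1}$
spans $\ker L(\bar\zeta)$, so $X_{n-1}$ is bounded as well. A convergent subsequence gives
the solution.
\end{proof}

\section{Two recursions in the collision limit}\label{sec:coll}

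\begin{proposition}[Obstruction near collision]\label{prop:coll}
For $j=1,2$ and every $e$ sufficiently close to $1$, the cylinder $\Sigma_j(\zeta)$ has a
point over $e$ that is not removable.
\end{proposition}

We choose the masses as follows, using Lemma~\ref{lem:curves}(i) to solve the equation
$27\sigma=\beta_j(e,\zeta)$ near $(1,0,0)$.
\begin{itemize}
\item On the lower curve, $m_1=\eta^{7/4}$, so that $m_2=-m_1+O(m_1^2)$ and
$\sigma\lesssim\eta^5$.
\item On the upper curve, $m_k=\alpha_k\mu$ for $k=1,2$, where $\alpha_1+\alpha_2=1$ and
$\alpha_1>1$ is a large constant depending only on $\zeta$. Then
$\mu\sim\sigma\asymp\eta^{1/2}$.
\end{itemize}
Suppose that these points are removable along a sequence $\eta\to0$. We pass to
subsequences freely and derive a contradiction. Write $m=\max(|m_1|,|m_2|)$ and
$\ell=\log(1/\eta)$. Implied constants are independent of $\eta$.

\subsection{Half-orbits with mixed boundary data}

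Let $Y(t;Z)$ be the Kepler orbit with elements $Z=(E,G,T,\varpi)$, namely the energy, the
angular momentum, and the time and argument of pericenter. The reference orbit has
$Z_*=(-\frac12,\eta,0,0)$ and radius $R=R(t)$. The radius increases on $[0,\pi]$ from
$R(0)\asymp\eta^2$, and
\begin{equation}\label{eq:int}
 \int_0^\pi R^{-a}\,dt\asymp1,\ \ \ell,\ \ \eta^{3-2a}
 \quad\text{for}\quad a<\tfrac32,\ \ a=\tfrac32,\ \ a>\tfrac32,\ \text{ respectively}.
\end{equation}
We measure changes of the elements at time $t$ by
\[
 \|Z\|_t=R|E|+R^{-1/2}|G|+R^{-3/2}|T|+|\varpi| .
\]
There is a $c>0$ such that, for all small $\eta$ and $|t|\le\pi$, the functions $Y/R$ and
$R^{1/2}\dot Y$ are holomorphic and uniformly bounded on $\|Z-Z_*\|_t<c$, with $Y/R$
uniformly close to its reference value. Indeed, Kepler scaling by $R(t)$ reduces the claim
to $R=1$ and turns $\|\cdot\|_t$ into a fixed norm. In Levi-Civita form,
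$Y=\exp(i\varpi)u^2$ and $t-T=\int_0^s|u|^2$, where
\[
 u=\frac{G\cos\nu s}{\sqrt{1+\tilde e}}+\frac{i\sqrt{1+\tilde e}\,\sin\nu s}{2\nu},
 \qquad \nu^2=-E/2,\quad \tilde e=\sqrt{1+2EG^2}.
\]
These expressions are analytic across $E=0$ and $G=0$. The scaled reference values of
$(E,G,s)$ lie in a compact set on which $\tilde e\ge1/2$ and $dt/ds=1$, which gives
uniformity.

Let $Z_k(t)$, $k=1,2$, be the osculating elements of $y_k$, and put
$F_k=m_k\varrho^{-k}\Lambda$. Equations \eqref{eq:sides} are equivalent to Gauss's equations
\begin{equation}\label{eq:Gauss}
\begin{aligned}
 \dot E_k&=-\langle F_k,\partial_TY\rangle,& \dot T_k&=\langle F_k,\partial_EY\rangle,\\
 \dot G_k&=\langle F_k,\partial_\varpi Y\rangle,& \dot\varpi_k&=-\langle F_k,\partial_GY\rangle .
\end{aligned}
\end{equation}
After decreasing $c$, Cauchy's estimates show that the right sides are holomorphic in
$(Z_1,Z_2)$ and Lipschitz for $\|\cdot\|_t$ with constant $O(mR^{-3/2})$. They vanish when
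$Z_1=Z_2$.

Put $W(t)=A+BR^{-1/2}+CR^{-3/2}$ and $\varepsilon=m\bigl(\ell+C/(B\eta^2)\bigr)$, with the
following scales. The scale $D$ is used in the next subsection.
\begin{center}\small
\begin{tabular}{@{}lcccccc@{}}
\toprule
Curve & $m$ & $A$ & $B$ & $C$ & $D$ & $\varepsilon$\\
\midrule
lower & $\asymp\eta^{7/4}$ & $\eta^{7/4}$ & $\eta^{11/4}$ & $\eta^{13/4}$ & $C$ & $\asymp\eta^{1/4}$\\
upper & $\asymp\eta^{1/2}$ & $\eta^{1/2}$ & $\eta$ & $\eta^{3}$ & $A$ & $\asymp\eta^{1/2}\ell$\\
\bottomrule
\end{tabular}
\end{center}
In both cases $W$ is bounded and $W(\pi)\asymp A$.

\begin{lemma}[Uniform half-orbits]\label{lem:half}
Let $a_1,a_2$ be complex element vectors with $\|a_k-Z_*\|_t\le c/2$ and
$\|a_2-a_1\|_t\lesssim W(t)$ on $[0,\pi]$. For small $\eta$ there is a solution of
\eqref{eq:Gauss} on $[0,\pi]$, holomorphic in $(a_1,a_2)$, such that
\[
 \bigl(E_k(\pi),G_k(0),T_k(0),\varpi_k(\pi)\bigr)=a_k,\qquad
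 \|Z_k(t)-a_k\|_t\lesssim\varepsilon W(t).
\]
The increments of $E_k,G_k,T_k,\varpi_k$ over $[0,\pi]$ are bounded by constants times
\begin{equation}\label{eq:inc}
 (1,\ \eta^3,\ mA,\ \eta^2)\ \text{ on the lower curve},\qquad
 (m\eta^{-2},\ \eta,\ mA,\ m)\ \text{ on the upper curve}.
\end{equation}
Freezing $Z_k=a_k$ on the right of \eqref{eq:Gauss} changes each increment by
$O(\varepsilon)$ times its bound. The same statements hold on $[-\pi,0]$.
\end{lemma}

\begin{proof}
Integrate $E_k,\varpi_k$ from $\pi$ and $G_k,T_k$ from $0$. Passing from the norm at the
integration time $t'$ to the norm at time $t$ multiplies the components $E,\varpi,G,T$ by
\[
 R(t)/R(t'),\qquad 1,\qquad (R(t')/R(t))^{1/2},\qquad (R(t')/R(t))^{3/2}.
\]
Here $t'\ge t$ in the first two cases and $t'\le t$ in the last two. Each factor times
$W(t')$ is at most $W(t)$, except for the $C$-term in the $G$-component. By
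\eqref{eq:int}, the integral of that term against $R(t')^{-3/2}dt'$ is
$O(C\eta^{-2}R(t)^{-1/2})$.

In the norm $\sup_t\|Z_k-a_k\|_t/W(t)$, the integral operator therefore has size and
Lipschitz constant $O(\varepsilon)$ on a small fixed ball. The contraction principle gives
the solution. The increments of $E_k,G_k,T_k,\varpi_k$ are bounded by $m\int WR^{-a}dt$
with $a=\frac52,1,0,\frac32$, and \eqref{eq:int} gives \eqref{eq:inc}. The freezing error
obeys the same bounds with $\varepsilon W$ in place of $W$.
\end{proof}

\subsection{The matching relations}

An orbit starting on the section at $t=0$ has $T_1(0)=0$. We describe it by the vector
$X=(g,\delta,\tau,h^\pm,d^\pm,\theta^\pm,s)$, where $2\pi+s$ is its return time and
\begin{gather*}
 G_1(0)=\eta(1+g),\qquad (G_2-G_1)(0)=B\delta,\qquad T_2(0)=C\tau,\\
 2E_1(\pm\pi)=h^\pm-1,\qquad (E_2-E_1)(\pm\pi)=Dd^\pm,\qquad
 (\varpi_2-\varpi_1)(\pm\pi)=A\theta^\pm .
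\end{gather*}
For every $X$ in a small fixed polydisc, Lemma~\ref{lem:half} produces a forward and a
backward half-orbit, each normalized by rotation to $\varpi_1(\pm\pi)=0$. For fixed $\eta$,
the map from boundary data to the state at $t=0$ has the flow as a left inverse. It is
thus locally invertible, and every orbit close to the reference one arises in this way.

Let $\widehat X$ describe the image of such an orbit under $\Phi$. Then the following
holomorphic relations hold.
\begin{itemize}
\item[(R1)] The two half-orbits of $X$ have the same $E_1$, $E_2$, and $\varpi_2-\varpi_1$
at $t=0$.
\item[(R2)] The forward half-orbit of $X$, continued to time $\pi+s$, reaches the state at
time $-\pi$ of the backward half-orbit of $\widehat X$, up to rotation.
\end{itemize}
Now substitute the curve $\gamma(x)$ of \eqref{eq:rem}. We obtain $X(x)\in\mathfrak m^N$
with $X_1\ne0$, satisfying (R1) and (R2) with $\widehat X=X(\zeta x)$. The series
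$H(\gamma(x))$ is invariant under $x\mapsto\zeta x$, hence constant modulo $x^n$. This
gives a third relation.
\begin{itemize}
\item[(R3)] $H=-\sigma/2$ at $t=\pm\pi$.
\end{itemize}

Near $t=\pi$ we have $R\asymp1$, so the continuation in (R2) changes each element by
$O(mA|s|)$. Passing to the next pericenter adds $2\pi(-2E_k)^{-3/2}-2\pi-s$ to $T_k$.
With \eqref{eq:inc}, relation (R2) therefore gives, uniformly on the polydisc,
\begin{gather}
 s=2\pi(1-h^+)^{-3/2}-2\pi+o(1),\qquad \widehat h^-=h^++o(1),\qquad
 \widehat\theta^-=\theta^++o(1),\label{eq:common}\\
 C(\widehat\tau-\tau)=6\pi(1-h^+)^{-5/2}Dd^++O(D^2+mA).\label{eq:time}
\end{gather}
Since $y_0-y_1=-\varrho^2(y_2-y_1)$, we have $E_0-E_1=O(A)$ at $t=\pm\pi$. By \eqref{eq:H},
relation (R3) reads
\begin{equation}\label{eq:energy}
 \tfrac12\sigma h^\pm+m_0m_1Dd^\pm=O(m^2A).
\end{equation}

In each case below we normalize the relations so that they are uniformly bounded on the
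polydisc, and collect them into a map $\Psi_\eta$. Montel's theorem gives a limit $\Psi_0$
on a smaller polydisc. It is enough to identify this limit at real points.

\subsection{The lower curve}

Let $\kappa_1=\lim\sigma/\eta^5\ge0$. Divide \eqref{eq:time} by $C$ and \eqref{eq:energy}
by $m_1C=\eta^5$. Since $mA=\eta^{7/2}=o(C)$, the limits are
\begin{equation}\label{eq:low1}
 \widehat\tau-\tau=6\pi(1-h^+)^{-5/2}d^+,\qquad d^\pm=-\tfrac12\kappa_1h^\pm .
\end{equation}
The increments of $G_k$ are $o(B)$, and those of $\varpi_k$ are $o(A)$. Hence (R1) and (R2)
give $\widehat g=g$, $\widehat\delta=\delta$, and $\theta^+=\theta^-$ in the limit. We have
$\zeta^k\ne1$ for $1\le k<n$. Together with \eqref{eq:common}, this forces
$g=\delta=\theta^\pm=0$ for every limiting solution in $\mathfrak m^N$, and for every
vector in $\ker L(\zeta^k)$.

On this subspace we evaluate (R1) for $E_1$, using the frozen integrals of
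Lemma~\ref{lem:half}. The data now differ by $a_2-a_1=(Cd^\pm,0,C\tau,0)$. Since
$\sup W\to0$, we may linearize in this difference. The contribution of $Cd^\pm$ is
$O(mC\ell)$. For the contribution of $C\tau$, scale lengths by $\eta^2$ and times by
$\eta^3$. The orbit of $y_1$ converges locally uniformly to the parabola with $G=1$, the
time shift becomes $C\tau/\eta^3$, and the linearized integrand is dominated by a multiple
of $(R/\eta^2)^{-4}$. By Lemma~\ref{lem:mel}, the increment of $E_1$ over $[-\pi,\pi]$ is
$9\pi m_1\eta^{-2}(C\tau/\eta^3)+o(1)=9\pi\tau+o(1)$. Thus
\begin{equation}\label{eq:low2}
 h^+-h^-=18\pi\tau .
\end{equation}

Write $\xi=h^+$, so that $h^-(x)=\xi(\zeta^{-1}x)$. Equations \eqref{eq:common},
\eqref{eq:low1}, and \eqref{eq:low2} express every component of $X$ in terms of $\xi$, and
they give
\begin{equation}\label{eq:lowrec}
 \xi(\zeta x)-2\xi(x)+\xi(\zeta^{-1}x)=-54\pi^2\kappa_1\,\xi(1-\xi)^{-5/2}.
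\end{equation}
The same elimination shows that $\ker L(\zeta^k)$ is at most a line, and that it vanishes
unless $\lambda_k=54\pi^2\kappa_1$. By the first assertion of Lemma~\ref{lem:lim},
$54\pi^2\kappa_1=\lambda_1$. The second assertion then applies and produces a solution of
\eqref{eq:lowrec} with $\xi'(0)\ne0$. The Taylor coefficients of $\xi(1-\xi)^{-5/2}$ are
positive and rational, so this contradicts Lemma~\ref{lem:pos}.

\subsection{The upper curve}

Let $\kappa_2=\lim\mu/\eta^{1/2}\in(0,\infty)$. Divide \eqref{eq:time} and the relation
(R2) for $E_2-E_1$ by $A$, and divide \eqref{eq:energy} by $\sigma$. The limits, together
with \eqref{eq:common}, give $d^+=\widehat d^-=0$, $h^\pm=0$, and $s=0$. We may therefore
identify the other relations on the subspace where $d^\pm$, $h^\pm$, and $s$ vanish. Put
$g_1=1+g$ and $g_2=1+g+\delta$.

Consider first (R2) for $G_k$, divided by $\eta$. The frozen orbits satisfy
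$y_2=y_1(1+w)$ with $w=iA\theta^\pm+O(\eta R^{-1/2})$, and
$|y_1|=R(1+O(\eta R^{-1/2}))$. By \eqref{eq:Lam}, the frozen integrand is
\[
 \langle F_k,iy_k\rangle=(-1)^k\tfrac94m_kA\theta^\pm/R
   +O\bigl(m(\eta R^{-1/2}+W^2)/R\bigr).
\]
The error integrates to $O(m\eta\ell)=o(\eta)$, and $\int_0^\pi dt/R=\pi$. Adding the
forward half of $X$ and the backward half of $\widehat X$, and using
$\widehat\theta^-=\theta^+$, we obtain
\begin{equation}\label{eq:up1}
 \widehat g_1-g_1=-\tfrac{9\pi}2\kappa_2\alpha_1\theta^+,\qquad
 \widehat g_2-g_2=\tfrac{9\pi}2\kappa_2\alpha_2\theta^+ .
\end{equation}

Next consider (R1) for $E_2$, multiplied by $\eta^2/\mu$, and (R1) for
$\varpi_2-\varpi_1$, divided by $A$. Scale lengths and times as before, and put
$r=R/\eta^2$. The frozen orbits converge locally uniformly to the parabolas with elements
$(0,g_1,0,0)$ and $(0,g_2,\tau,0)$. Both normalized integrands are
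$O((A+r^{-1/2})r^{-3/2})$. The term with $A$ integrates to $O(A\ell)=o(1)$, and $r^{-2}$
is an integrable majorant in scaled time. The values $E_2(\pm\pi)$ are bounded and
$\alpha_2\ne0$, so Lemma~\ref{lem:mel} yields
\begin{equation}\label{eq:up2}
 \M_\tau=0,\qquad
 \theta^+-\theta^-=-\kappa_2(\alpha_2\M_{G_2}-\alpha_1\M_{G_1}),
\end{equation}
where $\M$ is evaluated at $(g_1,g_2,\tau)$.

By \eqref{eq:up1}, the series $\alpha_2g_1+\alpha_1g_2$ is invariant under
$x\mapsto\zeta x$ and hence equals $1$. Therefore $g_1=1-\alpha_1\delta$ and
$g_2=1+\alpha_2\delta$. Since $\M_{\tau\tau}(1,1,0)=9\pi$, the first equation in
\eqref{eq:up2} determines $\tau$. The critical value $K(G_1,G_2)$ of $\M$ in $\tau$ is
homogeneous of degree one, and $K(1,1+\delta)=\frac{9\pi}2\delta^2+O(\delta^3)$. Put
\[
 \mathcal K(\delta)=K(1-\alpha_1\delta,1+\alpha_2\delta)
   =(1-\alpha_1\delta)\,K\Bigl(1,1+\frac{\delta}{1-\alpha_1\delta}\Bigr).
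\]
Equations \eqref{eq:up1} and \eqref{eq:up2} become
$\widehat\delta-\delta=\frac{9\pi}2\kappa_2\theta^+$ and
$\theta^+-\theta^-=-\kappa_2\mathcal K'(\delta)$. With $\xi=\alpha_1\delta$ and
$\theta^-(x)=\theta^+(\zeta^{-1}x)$, this gives
\begin{equation}\label{eq:uprec}
 \xi(\zeta x)-2\xi(x)+\xi(\zeta^{-1}x)=-\tfrac{81}2\pi^2\kappa_2^2\,F_{\alpha_1}(\xi),
 \qquad F_{\alpha_1}(\xi)=\frac{\alpha_1}{9\pi}\mathcal K'(\xi/\alpha_1).
\end{equation}
Here $F_{\alpha_1}=\xi+O(\xi^2)$ depends only on $\alpha_1$. As $\alpha_1\to\infty$, it
converges coefficientwise to
\[
 \frac12\frac{d}{d\xi}\,\frac{\xi^2}{1-\xi}=\sum_{k\ge1}\frac{k+1}2\,\xi^k .
\]
We fix $\alpha_1$ at the outset so large that the last assertion of Lemma~\ref{lem:pos}
applies to $F_{\alpha_1}$.

All components of $X$ are again determined by $\xi$. As on the lower curve,
Lemma~\ref{lem:lim} gives first $\frac{81}2\pi^2\kappa_2^2=\lambda_1$ and then a solution
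of \eqref{eq:uprec} with $\xi'(0)\ne0$. This contradicts Lemma~\ref{lem:pos} and completes
the proof of Proposition~\ref{prop:coll}. \qed

\medskip
The constants can be checked against the linear theory. For $\lambda_1=4$, the relations
$54\pi^2\kappa_1=\lambda_1$ and $\frac{81}2\pi^2\kappa_2^2=\lambda_1$ give
\[
 \beta\sim8\sqrt2\,\pi^{-2}(1-e)^{5/2}\qquad\text{and}\qquad
 \beta\sim12\cdot2^{-1/4}\pi^{-1}(1-e)^{1/4}.
\]
These are the leading terms of $\beta_s$ and $\beta_m$ in \cite[Theorem~1.2]{HW}.

\section{Poles of the normal form and local integrals}\label{sec:nf}

We define $\E$ as the union of three sets of positive masses. In the first two, $\zeta$
runs over all roots of unity of order at least five, and $j=1,2$.
\begin{itemize}
\item The projections of the removable points of $\Sigma_j(\zeta)$.
\item The projections of the points of $\Sigma_j(\zeta)$ at which the other pair of
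multipliers also consists of roots of unity.
\item The masses with $\beta<1$ for which $\Gamma_0$ is resonant, including those with
$\beta=3/4$.
\end{itemize}
The first set lies in countably many analytic arcs by Proposition~\ref{prop:gen}. The
second involves countably many values of $\beta$ by Lemma~\ref{lem:curves}(ii). So does
the third, because at $e=0$ the frequencies satisfy $\omega_1^2+\omega_2^2=1$ and
$4\omega_1^2\omega_2^2=\beta$. From now on the masses lie outside $\E$.

\subsection{The normal form along the Kepler family}

Fix $(\beta,e_0)\in\St$. Near $\Gamma_{e_0}$ there are analytic symplectic coordinates
$(\varphi,J,z_1,z_2)$, with $I_j=|z_j|^2$, in which $\mathcal D=\{z=0\}$ and
\begin{equation}\label{eq:quad}
 H=h(J)+\Omega_1(J)I_1+\Omega_2(J)I_2+O(|z|^3),\qquad \omega_j=\Omega_j/h',\quad h'>0 .
\end{equation}
To obtain them, take action--angle variables on $\mathcal D$, apply the relative Darboux
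theorem, and perform the Floquet reduction of the quadratic part. The last step is
analytic in the base point because the multipliers are simple. If $e_0=0$, then
$(\varphi,J)$ are polar coordinates on a disc, and analyticity refers to the corresponding
Cartesian coordinates. The linear flow is $\dot\varphi=h'$, $\dot z_j=-i\Omega_jz_j$. Let
$\mathcal J$ be the interval of actions covered by the chart.

By Lemma~\ref{lem:curves}(iii), neither $\omega_j$ is constant. Hence for each $j$ the
points $J_*>0$ at which $\omega_j=p/n$, in lowest terms with $n\ge5$, are dense in
$\mathcal J$. At such a point the other frequency is irrational, by the definition of $\E$.
It follows that no relation $k\cdot\omega\in\mathbb Z$ with $k\in\mathbb Z^2\setminus\{0\}$
holds identically. All but countably many $J$ are therefore nonresonant.

Normalize $H$ in increasing powers of $z$, keeping $J$ as a variable. For a term
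$g(\varphi,J)z^a\bar z^b$ with $k=a-b\ne0$, the homological equation
$(h'\partial_\varphi-ik\cdot\Omega)\chi=g$ has the solution
\[
 \chi=\frac1{h'\,(\exp(-2\pi ik\cdot\omega)-1)}
      \int_0^{2\pi}\exp(-isk\cdot\omega)\,g(\varphi+s,J)\,ds .
\]
For $k=0$, everything but the $\varphi$-mean $\langle g\rangle$ is removed by
\[
 \chi=\frac1{2\pi h'}\int_0^{2\pi}s\,(g-\langle g\rangle)(\varphi+s,J)\,ds .
\]
Apart from the displayed denominators, these operations preserve analyticity, also at the
center of the disc. We obtain a formal series
\begin{equation}\label{eq:nf}
 \sum_{a\in\mathbb N^2}N_a(J)\,I^a ,
\end{equation}
in which each $N_a$ is meromorphic on $\mathcal J$ and analytic at every nonresonant $J$.
By uniqueness of the Birkhoff normal form, its Taylor expansion at a nonresonant $J(e)$ is
the normal form at $\Gamma_e$. (For $e>0$, a different Floquet frame changes the actions by
an integer linear map, which does not affect convergence.)

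Now let $\omega_j(J_*)=p/n$ as above, and put $\Delta(J)=n\Omega_j-ph'$. The only monomials
of degree at most $2n-2$ that are resonant at $J_*$ are the monomials in $I$ and their
products with $\exp(ip\varphi)z_j^n$ or its conjugate. A near-identity symplectic change,
analytic near the orbit $J=J_*$, therefore gives
\begin{equation}\label{eq:resnf}
 H=\mathcal N(J,I)+2\operatorname{Re}\bigl(c(J,I)\exp(ip\varphi)z_j^n\bigr)+O(|z|^{2n-1}),
\end{equation}
with $\mathcal N$ and $c$ polynomial in $I$. Write $c_0(J)=c(J,0)$.

\begin{proof}[Proof of Theorem~\ref{th:res}]
It remains to show that $c_0(J_*)\ne0$. Complexify, so that $z$ and $\bar z$ are
independent. Consider the initial points with $\varphi=0$, $J=J_*$, $z_j=x$, and all other
transverse variables zero. Modulo $x^n$, the only term of the vector field of
\eqref{eq:resnf} that perturbs their linear motion is $inc_0\exp(ip\varphi)z_j^{n-1}$, in
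the equation for $\bar z_j$.

If $c_0(J_*)=0$, the return map thus preserves this curve modulo $x^n$ and multiplies $x$
by $\zeta=\exp(-2\pi ip/n)$. After Kepler scaling and a change of section, this return map
is the restriction of $\Phi$ to a level of the angular momentum. We would obtain a
removable point of $\Sigma_1(\zeta)$ or $\Sigma_2(\zeta)$, which is excluded by the
definition of $\E$.
\end{proof}

\subsection{Divergence}

\begin{proof}[Proof of Theorem~\ref{th:div}]
The statements on nonresonance have been proved. For $J\ne J_*$ near $J_*$, remove the
second term of \eqref{eq:resnf} by a generating function of the same form, with leading
coefficient $\pm ic_0/\Delta$. Its bracket with $\mathcal N$ contains only the harmonics
$\exp(\pm ip\varphi)$ and contributes nothing to \eqref{eq:nf}.

The terms quadratic in $c$ begin in degree $2n-2$. There they equal half the transverse
Poisson bracket of the resonant term with the generating function, which is
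$\pm n^2|c_0|^2I_j^{n-1}/\Delta$. By uniqueness at the nonresonant values of $J$, the
coefficient of $I_j^{n-1}$ in \eqref{eq:nf} is
\[
 \pm\,n^2|c_0(J)|^2/\Delta(J)+(\text{a function analytic at }J_*).
\]
Since $\Delta(J_*)=0$ and $c_0(J_*)\ne0$, it has a pole at $J_*$.

Suppose that the normal form at a nonresonant $\Gamma_{e_0}$, $e_0\ge0$, converges on a
polydisc of radius $r$. Then the Taylor series at $J(e_0)$ of every $N_a$ has radius at
least $r$. Hence no $N_a$ has a pole in $\mathcal J$ within distance $r$ of $J(e_0)$. This
contradicts the density of the points $J_*$.
\end{proof}

\subsection{First integrals}

\begin{proof}[Proof of Theorem~\ref{th:int}]
By analyticity it suffices to prove $dF\wedge dH=0$ near one orbit, so we may assume
$e>0$. The restriction of $F$ to $\mathcal D$ depends only on $J$. Since $h'>0$, we may
subtract a function of $H$ and assume that $F$ vanishes on $\mathcal D$. Suppose that
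$F\ne0$, and let $F_r$ be its part of lowest degree $r\ge1$ in $z$. The degree-$r$ part of
$\{F,H\}=0$ is the homogeneous homological equation. No resonance holds identically, so
$F_r=F_r(J,I)$.

Pass to the coordinates \eqref{eq:resnf} near a point $J_*$, which does not change $F_r$.
The resonant term first enters $\{F,H\}$ in degree $r+n-2$. By induction, all terms of $F$
of smaller degree depend only on $(J,I)$, and so they commute with $\mathcal N$. Let
$P(J,I)\exp(ip\varphi)z_j^n$ be the component of $F$ of this form in degree $r+n-2$. The
corresponding component of $\{F,H\}=0$ is
\[
 \Delta(J)\,P(J,I)=\pm\,n\,c_0(J)\,\partial_{I_j}F_r(J,I).
\]
At $J_*$ the left side vanishes and $c_0\ne0$, so $\partial_{I_j}F_r(J_*,\cdot)=0$. These
points are dense for $j=1$ and for $j=2$. Thus $F_r$ does not depend on $I$, which is
impossible for a nonzero homogeneous polynomial of positive degree.
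\end{proof}

\appendix
\section{The Melnikov function of two parabolas}\label{app:mel}

\begin{lemma}[Parabolic increments]\label{lem:mel}
Let $y_k=Y(t;0,G_k,T_k,0)$ for $k=1,2$, with $G_k$ near $1$ and $T_k$ near $0$, and put
$\tau=T_2-T_1$. There is an analytic function $\M(G_1,G_2,\tau)$ such that the integrals
over $\R$ of the right sides of \eqref{eq:Gauss} for $E_k$ and $\varpi_k$ are
$-m_k\partial\M/\partial T_k$ and $-m_k\partial\M/\partial G_k$, respectively. It satisfies
\begin{gather*}
 \M(\lambda G_1,\lambda G_2,\lambda^3\tau)=\lambda\M(G_1,G_2,\tau),\\
 \M(1,1+\delta,\tau)=\tfrac{9\pi}2(\delta^2+\tau^2)+O(|\delta|^3+|\tau|^3).
\end{gather*}
\end{lemma}

\begin{proof}
Put $y_0=-\varrho y_1-\varrho^2y_2$, and let $d$ denote the differential in
$(G_1,G_2,T_1,T_2)$. As $|t|\to\infty$ we have $\Lambda=O(|t|^{-5/3})$,
$dy_0=O(|t|^{1/3})$, and $d\dot y_0=O(|t|^{-2/3})$, uniformly on a complex neighborhood of
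the parameters. Hence
\[
 \vartheta=-\int_\R\langle\Lambda,dy_0\rangle\,dt
\]
is an analytic one-form. The integrals in the statement are $-m_k\vartheta(\partial_{T_k})$
and $-m_k\vartheta(\partial_{G_k})$.

Since $y_1$ and $y_2$ are Kepler orbits, $\Lambda=\ddot y_0+f(y_0)$. The integral
truncated to $[-t,t]$ therefore equals
\[
 d\int_{-t}^t\Bigl(\tfrac12|\dot y_0|^2+\frac1{|y_0|}\Bigr)
 -\bigl[\langle\dot y_0,dy_0\rangle\bigr]_{-t}^t .
\]
Its exterior derivative is $O(t^{-1/3})$, so $\vartheta$ is closed. The form vanishes
where $y_1=y_2$, and we let $\M$ be the primitive that is zero there. Moreover,
$\vartheta(\partial_{T_1}+\partial_{T_2})=[E_0]_{-\infty}^{\infty}=0$, so $\M$ depends on
the times only through $\tau$. Kepler scaling gives the homogeneity.

For the Hessian take $G_1=1$ and $T_1=0$, and write $q=1+\cos v$, so that $dt/|y_1|=dv/q$.
To first order, $y_2=y_1(1+w)$ with
\[
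 w=\delta\bigl(q\cos v-i\sin v\,(2+\cos v)\bigr)-\tau\bigl(q\sin v+iq^2\bigr).
\]
By \eqref{eq:Lam}, the second variation of $\M$ is
\[
 \int_{-\pi}^{\pi}\Bigl(\tfrac94(w_2^2-w_1^2)-\tfrac{3\sqrt3}2w_1w_2\Bigr)\frac{dv}q .
\]
Discarding odd integrands, the coefficient of $\delta^2$ is
$\frac94\int\bigl((1-\cos v)(2+\cos v)^2-q\cos^2v\bigr)dv=9\pi$, and that of $\tau^2$ is
$\frac94\int(q^3-q\sin^2v)\,dv=9\pi$. The coefficient of $\delta\tau$ is a multiple of
$\int\bigl(\sin^2v\,(2+\cos v)-q^2\cos v\bigr)dv=2\pi-2\pi=0$.
\end{proof}

\end{document}
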